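# The maximum of the Ginibre characteristic polynomial converges in law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lambert's conjecture, the two-dimensional analogue of the Fyodorov–Hiary–Keating conjecture. The maximum of the centred log-characteristic polynomial of a complex Ginibre matrix, minus $\frac{1}{\sqrt2}\log N-\frac{3}{4\sqrt2}\log\log N$, converges in law. The limit is a Gumbel variable shifted by the logarithm of the total mass of a critical Gaussian multiplicative chaos.

## 1. Introduction

Let $G_N$ be an $N\times N$ matrix of independent complex Gaussians with mean $0$ and variance $1/N$. Let $\upsilon(z)=(|z|^2-1)/2$ in the unit disc $\mathbb D$ and $\upsilon(z)=\log|z|$ outside it. Put
$$\Psi_N(z)=\log|\det(G_N-z)|-N\upsilon(z),\qquad a_N=\frac{\log N}{\sqrt2}-\frac{3\log\log N}{4\sqrt2}.$$
Lambert [L, Section 1] conjectured that $\max_{\mathbb D}\Psi_N-a_N$ converges in law.

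**Previous results.** Lambert proved the leading order $\max_{|z|\le\rho}\Psi_N=(1+o(1))\log N/\sqrt2$ for $\rho<1$. This was extended to Coulomb gases by Lambert–Leblé–Zeitouni [LLZ] and Peilen [Pe], and to i.i.d. matrices by Cipolloni–Landon [CL]. Bourgade–Dubach–Hartung–Keles [BDHK] proved convergence to subcritical chaos and raised the finer orders of the maximum as a problem. A recent preprint of Cai–Fang–Guo [CFG] treats the critical chaos measure on smaller discs. To my knowledge, neither the $\log\log N$ term nor tightness of the maximum was known.

For the circular ensembles, whose spectrum is one-dimensional, tightness was proved in [CMN] and convergence in [PZ], and the limit was identified in [LNPZ]. Those proofs use the Szegő recursion, which is not available here.

**The result.** Let $\mathsf X$ be the centred Gaussian field on $\mathbb D$ with covariance $-\log|z-w|$. Let $\mathsf X_K(z)$ be its average over the circle of radius $e^{-K}$ about $z$, which has variance $K$. The critical chaos of $\mathsf X$ is
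$$Z(dz)=\lim_{K\to\infty}(2K-\mathsf X_K(z))\,e^{2\mathsf X_K(z)-2K}\,d^2z. \tag{1}$$

**Theorem 1.** *Almost surely $0<Z(\mathbb D)<\infty$. There is a constant $C_*\in(0,\infty)$ such that, for every $\rho\in(0,1]$ and every continuous $\phi:\overline{\mathbb D}\to\mathbb R$,*
$$\lim_{N\to\infty}\mathbb P\big(\Psi_N(z)\le a_N+\phi(z)\text{ for all }|z|\le\rho\big)=\mathbb E\exp\Big(-C_*\int_{|z|<\rho}e^{-2\sqrt2\,\phi}\,dZ\Big).$$
*In particular, with $\mathcal G$ a standard Gumbel variable independent of $Z$,*
$$\max_{\overline{\mathbb D}}\Psi_N-a_N\ \Longrightarrow\ \frac{\mathcal G+\log(C_*Z(\mathbb D))}{2\sqrt2}.$$

By the maximum principle, this is also the maximum over $\mathbb C$. The constant $C_*$ is not computed explicitly.

**Method.** For one estimate we use an idea of Deaño, McLaughlin, Molag and Simm [DMMS]. Following [BBLM, WW], they use Green's theorem to turn a planar problem with a point charge into a contour problem. They then keep the contours away from the singularity, so that no local model has to be solved.

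Section 3 applies this idea directly and gives a moment bound that is uniform up to the edge of the spectrum. In the rest of the proof, Green's formula splits the field into a circle average and a local part, and the microscopic structure of the local part is never analysed. Instead, enlarging the circle shows that the tail of its maximum solves a heat equation with a localised source.

Reading a tail from a heat equation is familiar from the Fisher–KPP equation [NRR]. The final combination of coarse and fine fields is modelled on [BDZ] and on the Chen–Stein method.

## 2. Notation and quoted results

Constants $C,c>0$ may change from line to line, and $g$ denotes a standard normal variable. Put $R=\sqrt N=e^T$ and $m_t=2t-\frac34\log t$.

The eigenvalues $\lambda$ of $RG_N$ form a determinantal process, with law $\mathbb P_N$. Its kernel $\Pi_N$ is the projection of $L^2(\mathbb C)$ onto the span of $\psi_k=z^ke^{-|z|^2/2}/\sqrt{\pi k!}$, $0\le k<N$. The case $N=\infty$ is a stationary process $\mathbb P_\infty$, with $|\Pi_\infty(z,w)|=\pi^{-1}e^{-|z-w|^2/2}$. Write $X(f)=\sum f(\lambda)-\mathbb E\sum f(\lambda)$.

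Let $U(z)=\pi^{-1}\int_{|w|<R}\log|z-w|\,d^2w$ and $f_{z,t}(w)=\log\max(|w-z|,e^t)$. Define
$$\begin{aligned}
h(z)&=\sqrt2\,\Psi_N(z/R)=\sqrt2\Big(\sum\log|z-\lambda|-U(z)\Big),\\
S_t(z)&=\sqrt2\Big(\sum\log\min(e^{-t}|\lambda-z|,1)+\tfrac12e^{2t}\Big),\\
H_t(z)&=h(z)-S_t(z)=\sqrt2\Big(\sum f_{z,t}(\lambda)-U(z)-\tfrac12e^{2t}\Big).
\end{aligned}$$
The variable $S_t(z)$ depends only on the points in the disc $D(z,e^t)$, and it is centred under $\mathbb P_\infty$. If this disc lies in $D(0,R)$, then $H_t(z)$ is the average of $h$ over its boundary, by the Green–Jensen formula.

We use the following results.

**(F1)** [Ly, Section 3] A determinantal process whose kernel is a locally trace-class positive contraction is negatively associated: increasing functions of the points in disjoint sets have nonpositive covariance. If two such kernels satisfy $\Pi\le\Pi'$, the second process stochastically dominates the first.

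**(F2)** [Ko] For $N\le\infty$, the set $\{|\lambda|^2\}$ has the law of $\{\Gamma_k\}_{1\le k\le N}$, where the $\Gamma_k$ are independent Gamma$(k,1)$ variables.

**(F3)** [RV] If $f=\log|\cdot|*\sigma$ with $\sigma\in C_c^\infty(\mathbb D)$ real, then $\sqrt2X(f(\cdot/R))$ converges in law to $\int\mathsf X\sigma$.

**(F4)** [DRSV], [Po, Theorem 1.1] The limit (1) exists in probability when tested against $C_c(\mathbb D)$, and $Z$ almost surely charges every open set.

The references state (F4) for the Dirichlet free field. It transfers to $\mathsf X$, which is that field plus an independent harmonic function, because the critical measures without the linear factor tend to zero. Also, $Z$ almost surely gives no mass to a fixed circle $|z|=\rho$. Indeed, this can fail for only countably many $\rho$, while by scaling a failure at one radius implies failure at all smaller radii.

**Consequences of (F1).** If $F\in[0,1]$ depends on the points in $A$, then $\#A\pm F$ are increasing, where $\#A$ counts those points. So, as in [PDL], for $F,F'\in[0,1]$ depending on disjoint sets $A,A'$,
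$$|\mathrm{Cov}(F,F')|\le-\mathrm{Cov}(\#A,\#A')=\int_A\int_{A'}|\Pi|^2. \tag{2}$$
In the same way, trace-class kernels $\Pi\le\Pi'$ give laws at total variation distance at most $\mathrm{tr}(\Pi'-\Pi)$. For unordered kernels with $\delta=\|\Pi-\Pi'\|_1\le1$, both $\Pi/(1+\delta)$ and $\Pi'/(1+\delta)$ lie below the contraction $(\Pi+(\Pi'-\Pi)_+)/(1+\delta)$. Hence
$$d_{TV}\le C\delta(1+\mathrm{tr}\,\Pi). \tag{3}$$

On $\{|z|\le R-\sqrt R\}$, a Poisson tail bound gives $(\Pi_\infty-\Pi_N)(z,z)\le Ce^{-cR}$. On this region, therefore,
$$d_{TV}(\mathbb P_N,\mathbb P_\infty)\le Ce^{-cR},\qquad \mathbb E_Nh(z)=\mu+o(1)\ \text{ uniformly},\qquad \mu=\sqrt2/4. \tag{4}$$
For the second statement, note that $\mathbb E_Nh$ is radial with Laplacian $O(e^{-cR})$, and compute $\mathbb E_Nh(0)$ from (F2).

## 3. Green's theorem and exponential moments

**Lemma 2.** *Fix $\beta>0$. Uniformly in large $N$, in $z\in\mathbb C$ and in $0\le s\le t$:*

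*(a) $\mathbb E_Ne^{\beta h(z)}\le Ce^{\beta^2T/2}$.*

*(b) $\mathbb E_\infty e^{\beta S_t(z)}\asymp e^{\beta^2t/2}$.*

*(c) $\mathbb E_Ne^{\beta H_t(z)}\le Ce^{\beta^2(T-t)/2}$ and $\mathbb E_\infty e^{\beta(S_t-S_s)(z)}\le Ce^{\beta^2(t-s)/2}$.*

*Proof.* Put $a=\beta/\sqrt2$. Stirling's formula gives
$$\prod_{k=1}^n\frac{\Gamma(k+a)}{\Gamma(k)}\asymp(n/e)^{an}n^{a^2/2}. \tag{5}$$

(a) For $x>0$, the function $z^j(\bar z-x)^k|z-x|^{2a}e^{-|z|^2}$ is the $\bar\partial$-derivative of
$$z^j|z-x|^{2a}(\bar z-x)^{k+1}e^{-xz}\int_0^1\tau^{a+k}e^{-\tau z(\bar z-x)}\,d\tau.$$
Apply Green's theorem on a disc whose radius tends to infinity. On its boundary, $\int_0^1$ can be replaced by $\int_0^\infty$ with vanishing error. Thus
$$\int z^j(\bar z-x)^k|z-x|^{2a}e^{-|z|^2}\frac{d^2z}\pi=\frac{\Gamma(a+k+1)}{2\pi i}\oint z^{j-k-1}(1-x/z)^ae^{-xz}\,dz.$$
By Andréief's identity and the rescaling $z\to xz$,
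$$\mathbb E_N\prod|x-\lambda|^{2a}=D_N\prod_{k=1}^N\frac{\Gamma(k+a)}{\Gamma(k)}.$$
Here $D_N$ is the Toeplitz determinant of $(1-1/z)^ae^{-qz}$ on any circle $|z|=\varrho>1$, and $q=x^2$.

For $x\le R$ we have $2U(x)=N\log N-N+q$. By (5), we must show that $D_N\le Ce^{aq}$. It suffices to treat $q_0\le q\le N$ for a large constant $q_0$. The other values of $x$ follow from the maximum principle: $\mathbb E_N\prod|z-\lambda|^{2a}$ is radial and subharmonic, and $\mathbb E_Ne^{\beta h}$ is subharmonic on $\{|z|>R\}\cup\{\infty\}$.

Let $b_n$ and $c_n$ be the Laurent coefficients in $|z|>1$ of $b=(1-1/z)^ae^{qz}$ and $c=1/b$. The Borodin–Okounkov identity [BO] states that $D_N=e^{aq}\det(1-\mathcal B\mathcal C)$, where
$$\mathcal B_{jl}=\varrho^{j+l}b_{j+l},\qquad \mathcal C_{lk}=\varrho^{-k-l}c_{-k-l},\qquad j,k\ge N,\quad l\ge1.$$
Put $\delta=q^{-1/2}$ and $\varrho=e^{3\delta}$. We estimate the coefficients, for $n>N$, on contours that avoid the branch point $1$.

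On $z=e^{4\delta+i\theta}$, $|\theta|\le\pi$, we have $|b|\le C(\delta+|\theta|)^ae^{q+4\delta q-cq\theta^2}$. Therefore
$$|b_n|\le C\delta^{1+a}e^{q}e^{-4\delta(n-q)}.$$
On the boundary of the rectangle $[-\delta,1+\delta]\times[-\delta,\delta]$ we have $|1-1/z|^{-a}\le C\delta^{-a}$ and $|z|\le e^{2\delta}$. With $\xi=\mathrm{Re}\,z$, we also have $|z|^qe^{-q\xi}\le Ce^{-q-cq(\xi-1)^2}$ there. For $\xi\ge\frac12$ this follows from $|z|^q\le C\xi^q$, and for $\xi\le\frac12$ from $|z|e^{-\xi}\le e^{-1-c}$. Therefore
$$|c_{-n}|\le C\delta^{1-a}e^{-q}e^{2\delta(n-q)}.$$
It follows that
$$\|\mathcal B\|_{HS}\|\mathcal C\|_{HS}\le C\delta^2\sum_{n>N}(n-N)e^{-2\delta(n-q)}\le C.$$
So the Fredholm determinant is bounded, which proves (a).

(b) Put $n=e^{2t}$. By (F2), the expectation is $e^{an}\prod_k\mathbb E\min(\Gamma_k/n,1)^a$. This equals
$$e^{an}\prod_{k\le n}\frac{\Gamma(k+a)}{n^a\Gamma(k)}\cdot\prod_{k\le n}\mathbb E\min(1,n/\Gamma_{k+a})^a\cdot\prod_{k>n}\mathbb E\min(\Gamma_k/n,1)^a.$$
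The last two products are at most $1$. They are bounded below by Jensen's inequality, because $\mathbb E\log_+(\Gamma_{k+a}/n)$ for $k\le n$ and $\mathbb E\log_+(n/\Gamma_k)$ for $k>n$ are $O(n^{-1/2}e^{-c|k-n|/\sqrt n})$. Now use (5).

(c) $S_t(z)$ is a decreasing function of the configuration in $D(z,e^t)$. Since there are exactly $N$ points, $H_t(z)$ equals $\sqrt2\sum\log_+(e^{-t}|\lambda-z|)$ plus a constant. This is an increasing function of the configuration outside the disc. The two parts of (F1) give
$$\mathbb E_Ne^{\beta h}\ge\mathbb E_Ne^{\beta H_t}\,\mathbb E_Ne^{\beta S_t}\ge\mathbb E_Ne^{\beta H_t}\,\mathbb E_\infty e^{\beta S_t},$$
which proves the first bound. For the second, $S_s(0)$ and $(S_t-S_s)(0)$ are both increasing in each $\Gamma_k$. Apply Harris's inequality and (b). ∎

## 4. Regularity and screening

**Lemma 3.** *For bounded Lipschitz $f:\mathbb C\to\mathbb R$,*
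$$\log\mathbb E_Ne^{X(f)}\le Ce^{\mathrm{osc}f}\int|\nabla f|^2.$$
*The same holds for $N=\infty$ if $f$ has compact support.*

*Proof.* We have
$$\mathrm{Var}_NX(f)=\|(1-\Pi_N)f\Pi_N\|_{HS}^2\le\|(1-\Pi_\infty)f\Pi_\infty\|_{HS}^2+\sum_{j<N\le k}|\langle f\psi_j,\psi_k\rangle|^2.$$
The first term equals $\frac12\iint|f(z)-f(w)|^2|\Pi_\infty(z,w)|^2$, which is at most $C\int|\nabla f|^2$. If $f_l(r)$ are the angular Fourier coefficients of $f$, the second term is at most
$$\sum_{l\ge1}l\sup_r|f_l(r)|^2\le\sum_{l\ge1}\int\big(|f_l'|^2+l^2r^{-2}|f_l|^2\big)r\,dr\le C\int|\nabla f|^2.$$

Tilting by $e^{\tau X(f)}$ gives the determinantal process of the projection $\Pi^\tau$ onto $w\,\mathrm{Ran}\,\Pi_N$, where $w=e^{\tau f/2}$. On $\mathrm{Ran}\,\Pi_N$ put $A=(\Pi_Nw^2\Pi_N)^{-1/2}$. Then $wA$ is an isometry onto the range of $\Pi^\tau$, and
$$(1-\Pi^\tau)fwA=(1-\Pi^\tau)\,w\,(1-\Pi_N)f\Pi_N\,A.$$
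So the tilted variance is at most $e^{\tau\,\mathrm{osc}f}\,\mathrm{Var}_NX(f)$. Integrate twice in $\tau$. The case $N=\infty$ follows from (4) and Fatou's lemma. ∎

**Lemma 4.** *Consider the function of $(z,s)$ given by $H_s(z)-\mathbb E_NH_s(z)$ under $\mathbb P_N$, or by $S_t(z)-S_s(z)$, $s\le t$, under $\mathbb P_\infty$. Let $0<\epsilon\le1$. Let $\omega$ be its oscillation over $|s-s_0|\le3\epsilon$ and $z$ in a square of side $\epsilon e^{s_0}$. Then $\mathbb Ee^{\zeta\omega/\sqrt\epsilon}\le C_\zeta$ for every $\zeta>0$.*

*Proof.* Put $d=e^{-s_0}|z-z'|+|s-s'|$. The increment between $(z,s)$ and $(z',s')$ is $X(f)$, where $\|f\|_\infty\le Cd$ and $\int|\nabla f|^2\le Cd$. By Lemma 3, the increment divided by $\sqrt d$ has uniformly bounded exponential moments of every order.

Dyadic chaining gives $\omega/\sqrt\epsilon\le C\sum_i2^{-i/2}\xi_i$, where $\xi_i$ is the largest modulus among $C8^i$ such normalised increments. Thus $\mathbb Ee^{\zeta\xi_i}\le C_\zeta8^i$ for every $\zeta$. Hölder's inequality with weights proportional to $2^{-i/2}$ finishes the proof. ∎

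The same chaining applies to $\mathsf X_K$ on squares of side $\epsilon e^{-K}$.

Cover a square $Q$ of side $e^t$ by squares of side $e^s$. Lemmas 2(c) and 4 and Cauchy–Schwarz give
$$\mathbb E_\infty\exp\big(\beta\max_Q(S_t-S_s)\big)\le e^{C_\beta(t-s+1)},\qquad0\le s\le t. \tag{6}$$

The next lemma says that the points in a disc do not feel a potential that is harmonic there. Its proof is a kernel approximation in the spirit of [AHM].

**Lemma 5.** *Let $D'\Subset D\Subset\mathbb D$ be discs. Let $f$ be real, Lipschitz, compactly supported, and harmonic in $D$. Let $F_N\in[0,1]$ depend on the points in $RD'$, and let $F_N'\in[0,1]$ depend on the points outside $RD$. Then*
$$\mathbb E_N\big[(F_N-\mathbb E_NF_N)\,F'_N\,e^{X(f(\cdot/R))}\big]\to0.$$

*Proof.* Choose $w$ with $|w|=e^{f(\cdot/R)/2}$ that is holomorphic on $RD$. The tilted process is determinantal, and its kernel is the projection $\Pi_V$ onto $V=w\,\mathrm{Ran}\,\Pi_N$. Let $x\in RD'$ and $k_x=\Pi_\infty(\cdot,x)$. We claim that
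$$\|\Pi_V(\cdot,x)-k_x\|_{L^2}\le CR^{-10}. \tag{7}$$

For $\chi\in V$, the function $\chi(z)e^{|z|^2/2}$ is holomorphic on $D(x,cR)$. The mean value property gives $\langle\chi,k_x1_{D(x,cR)}\rangle=(1-e^{-c^2N})\chi(x)$. Hence $\Pi_V(\cdot,x)-\Pi_Vk_x$ is exponentially small in $L^2$, and it remains to approximate $k_x$ by an element of $V$.

Let $p$ be the Taylor polynomial of degree $9$ of $1/w$ at $x$. Since $w$ is bounded, $|w(z)p(z)-1|\le C(|z-x|/R)^{10}$ on all of $\mathbb C$. So $\|wpk_x-k_x\|\le CR^{-10}$. The numbers $\pi|\langle k_x,\psi_j\rangle|^2$ are Poisson weights with mean $|x|^2\le(1-c)N$. Therefore $pk_x$ is within $Ce^{-cN}$ of $\mathrm{Ran}\,\Pi_N$. This proves (7).

By (7), the restrictions of $\Pi_V$ and $\Pi_\infty$ to $RD'$ differ by $O(R^{-8})$ in trace norm. By (3) and (4), the tilted mean of $F_N$ is $\mathbb E_NF_N+o(1)$. By (7) and (2), the tilted covariance of $F_N$ and $F_N'$ is $o(1)$. The normalising constant of the tilt is bounded, by Lemma 3. ∎

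## 5. The tail of the local maximum

In this section the law is $\mathbb P_\infty$, and $s,t$ are positive integers. For a square $Q$ of side $\ell$, put
$$P_t(\ell,v)=\mathbb P(\max_QS_t>v),\qquad u_t(v)=P_t(e^t,v).$$
Since $S_0\le1$, the bound (6) gives a constant $C_1\ge1$ such that
$$u_t(v)\le e^{10C_1t-20v}\ \text{ for all }v,\qquad\text{and so}\qquad u_t(v)\le e^{-10v}\ \text{ for }v\ge C_1t. \tag{8}$$

### 5.1 Enlarging the circle

**Lemma 6.** *Let $e^{-t/2}\le\epsilon\le1$, $\ell\le\epsilon e^t$ and $\delta=\epsilon^{1/10}$. For all $v$,*
$$\mathbb EP_t(\ell,v-g+\delta)-Ce^{-1/\delta}\le P_{t+1}(\ell,v)\le\mathbb EP_t(\ell,v-g-\delta)+Ce^{-1/\delta}.$$

*Proof.* We may assume that $\epsilon$ is small. Centre $Q$ at $0$, and put
$$n=e^{2t}\ge\epsilon^{-4},\qquad n_0=ne^{2\epsilon},\qquad n_1=ne^{4\epsilon},\qquad n_2=ne^2.$$
The variable $M=\max_QS_t$ depends only on the points in $B=\{|z|^2\le n_0\}$. Let $\Delta=S_{t+1}(0)-S_{t+2\epsilon}(0)$. By Lemma 4, $|\max_QS_{t+1}-M-\Delta|\le\epsilon^{1/4}$ outside an event of probability $C\exp(-\epsilon^{-1/4})$.

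*The joint law of $M$ and $\Delta$.* Sample the $\Gamma_k$ and let $J=\{k:\Gamma_k\le n_0\}$. Given these, sample in $B$ the determinantal projection process of $\mathrm{span}\{\psi_{k-1}1_B:k\in J\}$. Take $(\Gamma_k)_{k\notin J}$ as the squared moduli of the points outside $B$.

This gives the correct joint law of the inner points and the outer moduli. To see it for finite $N$, take a bounded function $F$ that is radial outside $B$. Then $\mathbb E_N\prod F(\lambda)=\det(A+A')$, where $A$ and $A'$ are the Gram matrices of the $\psi_{k-1}$ for the weights $F1_B$ and $F1_{B^c}$. Since $A'$ is diagonal, the determinant equals $\sum_J\det A_J\prod_{k\notin J}A'_{kk}$. This is the expectation of $\prod F$ in our construction. Now let $N\to\infty$.

In this construction,
$$\sqrt2\,\Delta=\sum_k\big(\chi(\Gamma_k)-\mathbb E\chi(\Gamma_k)\big),\qquad \chi(x)=\log\min(x/n_2,1)-\log\min(x/n_1,1).$$
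The function $\chi$ is constant on $[0,n_1]$ and zero on $[n_2,\infty)$.

*Gaussian approximation.* Each $\Gamma_k$ is a sum of $k$ independent exponentials. By the Komlós–Major–Tusnády theorem [KMT], we can construct independent pairs $(\Gamma_k,g_k)$, with $g_k$ standard normal, such that
$$\mathbb P\big(|\Gamma_k-k-\sqrt k\,g_k|>C\log k+x\big)\le Ce^{-cx}.$$
Let $E_k$ be the event that $|\Gamma_k-k|\le\max(k,n)^{0.6}$ and, if $k\le n_2$, that $|\Gamma_k-k-\sqrt kg_k|\le n^{0.2}$. Then $\mathbb P(E_k^c)\le C\exp(-c\max(k,n)^{0.2})$. Put
$$\xi_k=\chi(\Gamma_k)-\chi(k)-1_{\{n_1<k<n_2\}}\,g_k/\sqrt k.$$
On $E_k$, we have $\xi_k=O(n^{-0.4})$ if $k$ is within $Cn^{0.6}$ of $n_1$ or $n_2$. For the other $k\in(n_1,n_2)$ we have $\xi_k=O(n^{-0.8})$, and for all remaining $k$ we have $\xi_k=0$. The squares of these bounds sum to $O(n^{-0.2})$. Also $\sum_k\mathbb E[|\xi_k|;E_k^c]\le Ce^{-cn^{0.2}}$. Hoeffding's inequality for the variables $\xi_k1_{E_k}$ now gives
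$$\mathbb P\Big(\Big|\Delta-\sum_{n_1<k<n_2}\frac{g_k}{\sqrt{2k}}\Big|>n^{-0.05}\Big)\le Ce^{-cn^{0.1}}.$$
The Gaussian sum equals $(1+O(\epsilon))g$ for a standard normal $g$.

On $\bigcap E_k$ we have $J=J\cap[1,n_1]$, because $n_1-n_0\ge n^{3/4}$. The set $J\cap[1,n_1]$ is independent of $g$. So, outside an event of probability $Ce^{-1/\delta}$, the variable $M$ agrees with a variable independent of $g$, and $|\Delta-g|\le\delta/2$. The lemma follows. ∎

### 5.2 An upper bound

We need a standard ballot estimate. For a standard Gaussian walk $B$ started at $0$, numbers $a,b\ge1$ and a unit interval $I$,
$$\mathbb P\big(B_i\ge-a-i^{1/5}\text{ and }B_{n-i}-B_n\ge-b-i^{1/5}\text{ for }i\le n/3,\ B_n\in I\big)\le\frac{Cab}{(1+n)^{3/2}}. \tag{9}$$
Here is a proof. Given the first and last thirds of the increments, the middle third contributes $C(1+n)^{-1/2}$. So it suffices to show that
$$\mathbb P(B_i\ge-a-i^{1/5}\text{ for }i\le n)\le Ca(1+n)^{-1/2}.$$
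Without the term $i^{1/5}$ this is classical, so (9) holds for flat barriers. In general, decompose according to the time $k$ of the minimum. By the flat case, time $k$ contributes at most
$$C\min\big((1+k)^{-1/2},\,(a+k^{1/5})^2(1+k)^{-3/2}\big)\,(1+n-k)^{-1/2}.$$
Summing over $k$ gives the claim.

**Proposition 7.** *If $L\ge100$, $-\infty<y\le L$ and $\min(t,L)^{-100}\le\epsilon\le1$, then*
$$P_t(\epsilon e^t,m_t+y)\le CL\epsilon^2e^{-2y}.$$
*In particular, $u_t(m_t+y)\le C(1+y_+)e^{-2y}$ for all $y$.*

*Proof.* Fix $s_0\ge100$ such that $s^{-100}\ge e^{-s/2}$ for $s\ge s_0$. For $t\le s_0$, use (8). Otherwise, for $s_0\le s\le t$, put
$$d_s=\min(s,L+t-s),\qquad\delta_s=d_s^{-10},\qquad b_s=-100\log d_s-\tfrac34\log s.$$
Let $\ell_s$ be the largest power of $2$ not exceeding $d_s^{-100}e^s$. It is nondecreasing in $s$. Define
$$V_s(x)=e^{2x}(e^s/\ell_s)^2P_s(\ell_s,2s+x).$$
By a union bound, it suffices to prove that $V_t(y-\frac34\log t)\le CLt^{-3/2}$.

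Divide a square of side $\ell_s$ into squares of side $\ell_{s-1}$, and apply Lemma 6 to each. The identity $\mathbb E[e^{2g-2}F(2-g)]=\mathbb EF(g)$ then gives
$$V_s(x)\le e^{2\delta_{s-1}}\mathbb EV_{s-1}(x+g-\delta_{s-1})+Ce^{2x-d_s^2}.$$
We use this inequality for $b_s<x\le C_1s$. For $x\le b_s$ we use $P_s\le1$, and for $x>C_1s$ we use (8). Together these give
$$V_s(x)\le1_{\{x>b_s\}}e^{2\delta_{s-1}}\mathbb EV_{s-1}(x+g-\delta_{s-1})+C\mathcal R_s(x),$$
where
$$\mathcal R_s(x)=s^{-3/2}e^{2(x-b_s)}1_{\{x\le b_s\}}+e^{2x-d_s^2}1_{\{b_s<x\le C_1s\}}+e^{-x}1_{\{x>C_1s\}}.$$
Moreover, $V_{s_0}\le C\mathcal R_{s_0}$ and $\sum\delta_s\le C$.

Start a walk at $W_t=y-\frac34\log t$, with $W_{s-1}=W_s+g_s-\delta_{s-1}$ for independent standard normal $g_s$. Let $\mathcal A_s$ be the event that $W_k>b_k$ for $s<k\le t$. Iterating the last inequality gives
$$V_t(W_t)\le C\sum_{s=s_0}^t\mathbb E[\mathcal R_s(W_s);\mathcal A_s].$$
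We have $W_t-b_t\le CL$ and $|b_{s+i}-b_s|\le C\log(1+i)$. So (9) yields
$$\mathbb P\big(\mathcal A_s,\ W_s-b_s\in[z,z+1]\big)\le CL(1+z_+)(1+t-s)^{-3/2}.$$

The first and third terms of $\mathcal R_s$ therefore contribute at most $CLs^{-3/2}(1+t-s)^{-3/2}$. So does the second term when $d_s=s$. These bounds sum to at most $CLt^{-3/2}$. When $d_s=L+t-s$, use instead
$$\mathbb Ee^{2W_s}\le t^{-3/2}e^{2y+2(t-s)}\le t^{-3/2}e^{2d_s}.$$
The second terms for these $s$ then sum to at most $Ct^{-3/2}$. ∎

### 5.3 An almost linear recursion

Let $\sigma_t$ be either $m_t$ or $2t$. We say that $\mathrm H(\sigma,\beta)$ holds if $u_t(\sigma_t+y)\le Ce^{-\beta y}$ for all $t$ and $y$. Proposition 7 gives $\mathrm H(m,\beta)$ for $0<\beta<2$.

**Lemma 8.** *There is an absolute constant $\kappa\in(0,\frac12)$ with the following property. Suppose that $1\le\beta\le6$ and that $\mathrm H(\sigma,\beta)$ holds. Let $y\ge0$, $v=\sigma_t+y$ and $e^{-\kappa y}\le\epsilon\le1$.*

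*(a) If two squares of side at most $e^t$ are at distance at least $\epsilon^2e^t$, the probability that the maximum of $S_t$ exceeds $v$ on both is at most $C\epsilon^4e^{-(\beta+1/2)y}$.*

*(b) $\epsilon^{-2}P_t(\epsilon e^t,v)=(1+O(\epsilon))u_t(v)+O(e^{-(\beta+1/2)y})$.*

*(c) $|u_{t+1}(v)-e^2\,\mathbb Eu_t(v-g)|\le Ce^{-(\beta+\eta)y}$, where $\eta=\kappa/40$.*

*Proof.* For $y\ge C_1t$, parts (a) and (c) follow from (8). For bounded $y$ they are trivial. In proving them we may therefore assume that $y$ is large and $y\le C_1t$.

(a) Put $j=\lceil2\log(1/\epsilon)\rceil+2$ and $s=t-j$. For small $\kappa$ we have $s\ge t/2$. By (6) with exponent $100$, the probability that $S_t-S_s$ exceeds $y/10$ somewhere on the two squares is at most $e^{Cj-10y}$. If it does not, the maximum of $S_s$ must exceed $\sigma_s+0.9y$ on both squares.

Each of these two events has probability at most $Ce^{2j-0.9\beta y}$. They depend on regions at distance at least $5e^s$, so by (2) their covariance is at most $Ce^{4t}\exp(-e^{2s})\le Ce^{-10y}$. The total probability is at most $C\epsilon^{-C_2}e^{-(\beta+0.8)y}$, with $C_2$ absolute. Take $\kappa\le0.3/(C_2+4)$.

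(b) A square of side $e^t$ is covered by $\epsilon^{-2}(1+O(\epsilon))$ squares of side $\epsilon e^t$. It also contains $\epsilon^{-2}/(1+O(\epsilon))$ such squares at mutual distance at least $\epsilon^2e^t$. Apply the union bound to the first family, and Bonferroni's inequality and (a) to the second.

(c) Take $\epsilon=e^{-\kappa y/4}$, which is at least $e^{-t/2}$ for small $\kappa$. Let $\ell=\epsilon e^t$ and $\delta=\epsilon^{1/10}=e^{-\eta y}$. By (b) at time $t+1$,
$$u_{t+1}(v)=e^2\epsilon^{-2}P_{t+1}(\ell,v)+O(\epsilon e^{-\beta y}).$$
Apply Lemma 6, and then (b) at time $t$ on the event $|g|\le y/4$. The quantity $\epsilon^{-2}(e^{-1/\delta}+\mathbb P(|g|>y/4))$ decays faster than any exponential in $y$. So, up to $O(\epsilon e^{-\beta y})$, the value $u_{t+1}(v)$ lies between the two numbers $e^2\mathbb Eu_t(v-g\pm\delta)$. Finally, for $|\theta|\le1$,
$$\Big|\frac d{d\theta}\mathbb Eu_t(v-g-\theta)\Big|=\big|\mathbb E[g\,u_t(v-g-\theta)]\big|\le Ce^{-\beta y}.$$
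Removing the shifts therefore costs $O(\delta e^{-\beta y})$. ∎

### 5.4 The sharp tail

**Proposition 9.** *There are constants $c_*>0$ and $C$ such that, for all $y\ge0$,*
$$\limsup_{t\to\infty}\big|e^{2y}u_t(m_t+y)-c_*y\big|\le C.$$

*Proof.* Put $p_t(x)=e^{2x}u_t(2t+x)$ and $x_t=-\frac34\log t$. Proposition 7 and the bound $u_t\le1$ give
$$p_t(x)\le Ct^{-3/2}\min\big(1+(x-x_t)_+,\ e^{2(x-x_t)}\big). \tag{10}$$
Let $\varphi_n$ be the $N(0,n)$ density, with $\varphi_0$ the point mass at $0$. Put $r_1=p_1$ and, for $k\ge2$,
$$r_k(x)=p_k(x)-\varphi_1*p_{k-1}(x)=e^{2x}\big[u_k(2k+x)-e^2\,\mathbb Eu_{k-1}(2k+x-g)\big].$$
For $x\ge x_k$, use Lemma 8(c) with $\sigma=m$ and $\beta=2-\eta/2$, or (8) if $k=1$. For $x<x_k$, use $u\le1$. We obtain
$$p_t=\sum_{k=1}^t\varphi_{t-k}*r_k,\qquad|r_k(x)|\le Ck^{-3/2}e^{-\eta|x-x_k|/2}. \tag{11}$$

The sums $A_0=\sum_k\int r_k$ and $A_1=\sum_k\int xr_k$ converge absolutely. By (11) and dominated convergence, $\sqrt{2\pi t}\,p_t(0)\to A_0$; the terms with $k>t/2$ contribute only $O(t^{-1/2})$. Thus (10) forces $A_0=0$.

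*Asymptotics.* Put $\mathcal K_n(y,z)=\varphi_n(y-z)-\varphi_n(y+z)$. Since $p_t(x_t-y)$ and $r_t$ are $O(t^{-3/2})$, (11) gives
$$p_t(x_t+y)=\sum_{k<t}\int\mathcal K_{t-k}(y,x-x_t)\,r_k(x)\,dx+O(t^{-3/2}),$$
uniformly in $y\ge0$. We split the sum into three ranges.

* For $k>t/2$, note that $\sum_{n\ge1}|\varphi_n'|$ is bounded, so $\sum_{n\geq 1}|\mathcal K_n(y,z)|\le C|z|$. These terms contribute $O(t^{-3/2})$, uniformly in $y$.
* For $\sqrt t<k\le t/2$, use $|\mathcal K_n(y,z)|\le Cy|z|n^{-3/2}$. For fixed $y$, these terms contribute $o(t^{-3/2})$.
* For $k\le\sqrt t$, use $\mathcal K_{t-k}(y,z)=\sqrt{2/\pi}\,yz\,t^{-3/2}+O_y((1+z^4)t^{-2})$. Since $A_0=0$, we have $\sum_{k\le\sqrt t}\int(x-x_t)r_k=A_1+O(t^{-1/4}\log t)$.

As $e^{2y}u_t(m_t+y)=t^{3/2}p_t(x_t+y)$, the estimate in the proposition holds with $c_*=\sqrt{2/\pi}\,A_1$. In particular $A_1\ge0$.

*Positivity.* Suppose that $A_1=0$. Then $\int p_t\to0$ and $\int xp_t\to0$. For fixed $a\ge0$, (10) gives $\int(a-x)_+p_t\to0$, and hence $\int(x-a)_+p_t\to0$. By Jensen's inequality, convolution with $\varphi_1$ does not decrease this last integral. Therefore, uniformly in $s$,
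$$\int(x-a)_+p_s\le\sum_{k>s}\int(x-a)_+|r_k|\le Ce^{-\eta a/2}.$$
Since $u_s$ is nonincreasing,
$$p_s(x')\ge e^{-2}p_s(x)\qquad\text{for }x-1\le x'\le x. \tag{12}$$
It follows that $\mathrm H(2t,2+\eta/2)$ holds.

This bound improves itself. Assume $\mathrm H(2t,\beta)$ with $2<\beta\le5$, and write $\hat p(\zeta)=\int e^{\zeta x}p(x)\,dx$. For $0<\zeta<\beta-2$, the numbers $\hat p_t(\zeta)$ are bounded in $t$. Iterating $\hat p_k=e^{\zeta^2/2}\hat p_{k-1}+\hat r_k$ then gives
$$\hat p_s(\zeta)=-\sum_{k>s}e^{-(k-s)\zeta^2/2}\,\hat r_k(\zeta). \tag{13}$$
Lemma 8(c) with $\sigma_t=2t$ gives $|r_k(x)|\le C\min(e^{2x},e^{-(\beta+\eta-2)x})$. So the right side of (13) is analytic in the region
$$|\mathrm{Im}\,\zeta|<\mathrm{Re}\,\zeta<\beta+\eta-2,$$
and it is locally bounded there, uniformly in $s$. The left side is analytic in this region by (8). Hence (13) holds throughout the region. Taking $\zeta=\beta+\eta/2-2$ and using (12), we get $\mathrm H(2t,\beta+\eta/2)$.

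After finitely many steps, $\mathrm H(2t,\beta)$ holds for some $\beta>5$. This implies $\mathbb Ee^{5S_t(0)}\le Ce^{10t}$. But Lemma 2(b) gives $\mathbb Ee^{5S_t(0)}\ge ce^{12.5t}$, a contradiction. ∎

## 6. The edge does not contribute

**Lemma 10.** *For every $x\in\mathbb R$,*
$$\lim_{\rho\uparrow1}\limsup_{N\to\infty}\mathbb P_N\Big(\max_{\rho R\le|z|\le R}h>m_T+x\Big)=0.$$

*Proof.* The function $h+|\cdot-z|^2/\sqrt2$ is subharmonic, so $e^{2h(z)}\le C\int_{D(z,1)}e^{2h}$. By Lemma 2(a) and Markov's inequality, the strip $0\le R-|z|\le e^4R^{3/4}$ contributes at most $CR^{7/4}R^2e^{-2m_T}=o(1)$.

The rest of the annulus is covered by the shells $e^{s+2}\le R-|z|\le e^{s+3}$, where $s$ is an integer and $j=T-s$ lies between $j_0=\log\frac1{1-\rho}$ and $T/4$. Cover each shell by $Ce^j$ squares $Q$ of side $e^s$ that meet it, and denote their centres by $z_Q$. The estimates (4) apply to the $e^s$-neighbourhood of every such square.

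We have $m_T-m_s\ge2j-1$. So for large $j_0$, the event $\max_Qh>m_T+x$ implies one of
$$\max_QS_s>m_s+0.54j,\qquad H_s(z_Q)>1.44j,\qquad\mathrm{osc}_QH_s>0.01j.$$
The first has probability at most $Cje^{-1.08j}+Ce^{-cR}$, by Proposition 7. The second has probability at most $Ce^{-1.03j}$, by Lemma 2(c) with $\beta=1.44$. The third has probability at most $Ce^{-2j}$, by Lemma 4. Summing over squares and shells gives $Ce^{-0.03j_0}+o(1)$. ∎

## 7. Proof of Theorem 1

Fix $\rho<1$ and a continuous function $x$ on $\overline{\mathbb D}$. We first prove
$$\mathbb P_N\big(h(Rz)\le m_T+\mu+x(z)\text{ for all }|z|\le\rho\big)\to\mathbb E\exp\Big(-c_*\int_{|z|<\rho}e^{-2x}\,dZ\Big). \tag{14}$$
It suffices to work along a subsequence on which $T$ converges modulo $1$. Put $\epsilon=K^{-4}$ and $L=K^{1/10}$. There are arbitrarily large $K$ for which, along this subsequence, $T-K-2\epsilon=t+o(1)$ with $t=t_N$ an integer. We let $N\to\infty$ first, and then $K\to\infty$ through such values.

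**Step 1: discretisation.** Take a grid of squares $Q_i$ of side $\epsilon e^{-K}$, with centres $z_i$. Keep either the squares contained in $\{|z|\le\rho\}$ or those meeting it. These two choices give the upper and lower bounds in (14), and the argument is the same for both. There are at most $C\epsilon^{-2}e^{2K}$ squares.

Split $Q_i$ into a frame of width $\epsilon^2e^{-K}$ and the remaining square, its core. Let $M_i$ and $M_i'$ be the maxima of $S_t(R\,\cdot)-m_t$ over the core and the frame, respectively. Put
$$Y_i=H_{T-K}(Rz_i)-\mu,\qquad\tilde Y_i=H_{T-K+\log5}(Rz_i)-\mu,\qquad y_i=2K+x(z_i)-Y_i.$$
By Lemma 4 and (4), outside an event of probability $C\epsilon^{-2}e^{2K}e^{-3K}$, we have
$$|H_t(Rz)-H_{T-K}(Rz_i)|\le2K\sqrt\epsilon=2/K\qquad\text{for all }i\text{ and }z\in Q_i.$$
Also $m_T-m_t\to2K+4\epsilon$. The right side of (14) is continuous under adding a small constant to $x$. It therefore suffices to show that the probability of
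$$\{\max(M_i,M_i')\le y_i\text{ for all }i\} \tag{15}$$
has the limit in (14).

**Step 2: the limit $N\to\infty$.** For fixed $K$, take any further subsequence along which the finite vector $(M_i,M_i',Y_i,\tilde Y_i)_i$ converges in law, allowing the value $-\infty$. We keep the same notation for the limit. By the same freedom to shift $x$, it suffices to estimate the probability of (15) under this limit law.

Write $j\sim i$ if $|z_i-z_j|\le3e^{-K}$. The limit has three properties.

(i) *The vector $(Y_i,\tilde Y_i)_i$ has the law of $(\mathsf X_K(z_i),\mathsf X_{K-\log5}(z_i))_i$.*

This follows from (F3) and (4). Radial mollification changes each test function by a compactly supported function with small supremum and small Dirichlet norm, and Lemma 3 controls the resulting error.

(ii) *The pair $(M_i,M_i')$ is independent of $\mathcal F_i=\sigma(Y_i;\ Y_j,M_j\text{ for }j\not\sim i)$. For $j\sim i$, the pair $(M_i,M_j)$ is independent of $\tilde Y_i$.*

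Before the limit, $(M_i,M_i')$ depends only on the points in $R\,D(z_i,(1-\epsilon)e^{-K})$. The test functions of $Y_i$ and of $Y_j$, $j\not\sim i$, are harmonic in $R\,D(z_i,e^{-K})$. The variables $M_j$, $j\not\sim i$, depend on points outside that disc.

Cut off the test functions outside $D(0,2R)$, which changes the statistics by $o(1)$ in probability. Apply Lemma 5 to every real linear combination of them. Lemma 3 gives uniform integrability, and uniqueness of Laplace transforms gives the independence. The second claim follows in the same way, using the disc $D(z_i,5e^{-K})$.

(iii) *Let $G(y)=\mathbb P(M_i>y)$. For all $y$,*
$$G(y)\le C\epsilon^2(L+y_+)e^{-2y},\qquad\mathbb P(M_i'>y)\le C\epsilon^3(L+y_+)e^{-2y}.$$
*For $y\ge L$ and $i\ne j$,*
$$G(y)=(1+O(1/L))\,c_*\epsilon^2ye^{-2y},\qquad\mathbb P(\min(M_i,M_j)>y)\le Ce^{-2.4y}.$$

By (4), these can be computed under $\mathbb P_\infty$. The first line is Proposition 7, with the frame covered by $C/\epsilon$ squares of side $\epsilon^2e^t$. The second line follows from Proposition 9 and Lemma 8(a),(b) with $\sigma=m$ and $\beta=1.9$.

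**Step 3: negligible contributions.** A Gaussian change of measure gives
$$\mathbb E[e^{-2y_i}F(y_i)]=e^{-2K-2x(z_i)}\,\mathbb EF\big(x(z_i)+\sqrt Kg\big). \tag{16}$$
Together with (ii) and (iii), this yields
$$\begin{aligned}
\sum_i\mathbb P(M_i'>y_i)&\le C\epsilon\sqrt K,\\
\sum_i\mathbb P(y_i<-L)&\le C\epsilon^{-2}e^{-2L},\\
\sum_i\mathbb P(M_i>y_i,\ |y_i|\le L)&\le C\sum_i\epsilon^2L\,\mathbb E[e^{-2y_i};|y_i|\le L]\le CL^2K^{-1/2}.
\end{aligned} \tag{17}$$
All three bounds tend to zero. Put
$$I_i=1_{\{M_i>y_i\ge L\}},\qquad\nu_i=G(y_i)1_{\{y_i\ge L\}},\qquad W=\sum I_i,\qquad\Lambda=\sum\nu_i.$$
Then the probability of (15) is $\mathbb P(W=0)+o(1)$. By (ii), (iii) and (16),
$$\mathbb E[I_i\mid\mathcal F_i]=\nu_i,\qquad\mathbb EW=\mathbb E\Lambda\le C\sqrt K,\qquad\sum_{j\sim i}\nu_j\le Ce^{-L}. \tag{18}$$

**Step 4: nearby pairs.** Let $j\sim i$ with $j\ne i$. Put $M=\min(M_i,M_j)$ and $D=\max(Y_i,Y_j)-\tilde Y_i$. If $I_iI_j=1$, then $M>\min(y_i,y_j)\ge L$. Hence
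$$I_iI_j\le Ce^{-4K}\,e^{2\tilde Y_i}\,e^{2D}\,e^{2M}1_{\{M>L\}}.$$
By (i), the pair $(Y_i-\tilde Y_i,Y_j-\tilde Y_i)$ is centred Gaussian with variances $\log5$, and it is independent of $\tilde Y_i$. By (ii), $M$ is also independent of $\tilde Y_i$. So tilting by $e^{2\tilde Y_i}$ changes neither the law of $D$ nor the law of $M$. Hölder's inequality under the tilted law, with exponents $11$ and $1.1$, gives
$$\mathbb EI_iI_j\le Ce^{-2K}\,\mathbb E[e^{2.2M};M>L]^{1/1.1}\le Ce^{-2K}e^{-L/6}.$$
There are at most $C\epsilon^{-4}e^{2K}$ such pairs. Therefore
$$\sum_i\sum_{j\sim i,\,j\ne i}\mathbb EI_iI_j\to0. \tag{19}$$

**Step 5: Poisson approximation.** For $0\le\theta\le1$, put $\Phi(\theta)=\mathbb E[\theta^We^{-\theta\Lambda}]$. Then $\Phi(0)=\mathbb P(W=0)$, $\Phi(1)=\mathbb Ee^{-\Lambda}$, and
$$\Phi'(\theta)=\sum_i\mathbb E\big[(I_i\theta^{W-I_i}-\nu_i\theta^W)e^{-\theta\Lambda}\big].$$
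In the $i$th term, replace $W-I_i$ and $W$ by $\sum_{j\not\sim i}I_j$, and replace $\Lambda$ by $\sum_{j\not\sim i}\nu_j$. These sums are $\mathcal F_i$-measurable, so the resulting expectation is zero by (18). The total cost of the replacements is at most
$$\sum_i\sum_{j\sim i}\mathbb E\big[I_iI_j1_{\{j\ne i\}}+I_i\nu_j+\nu_iI_j+\nu_i\nu_j\big].$$
This tends to zero by (18) and (19). Hence $\mathbb P(W=0)-\mathbb Ee^{-\Lambda}\to0$.

**Step 6: identification of the limit.** Since $\Lambda$ is a function of the $Y_i$, we may compute its law with $Y_i=\mathsf X_K(z_i)$. With probability tending to one, $\mathsf X_K$ oscillates by at most $1/K$ on every $Q_i$, and no $y_i$ is below $-L$. On this event, (iii) gives
$$\nu_i=(1+o(1))\,c_*\int_{Q_i}e^{-2x}(2K-\mathsf X_K)e^{2\mathsf X_K-2K}\,d^2z,$$
uniformly over the squares with $y_i\ge L$. The integrand is positive on these squares. Its absolute integral over the squares with $|y_i|\le L$ tends to zero in probability, by the last bound in (17).

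Now (F4), and the fact that $Z$ does not charge the circle $|z|=\rho$, give $\Lambda\to c_*\int_{|z|<\rho}e^{-2x}dZ$ in probability. This proves (14).

**Step 7: conclusion.** Lemma 10 and monotone convergence extend (14) to $\rho=1$. Lemma 10 and (14) for $\rho<1$ also show that $\max_{|z|\le R}h-m_T$ is tight from above. Taking $\rho=1$ and letting a constant $x$ tend to $+\infty$ in (14) therefore gives $Z(\mathbb D)<\infty$ almost surely. Positivity of $Z(\mathbb D)$ is part of (F4).

Finally, $m_T=\sqrt2\,a_N+\frac34\log2$. Taking $x=\sqrt2\,\phi-\frac34\log2-\mu$ in (14) gives Theorem 1, with $C_*=2^{3/2}e^{1/\sqrt2}c_*$. ∎
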